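\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\D}{{\mathrm D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CD}{{\sf CD}}
\newcommand{\MCP}{{\sf MCP}}
\newcommand{\RCD}{{\sf RCD}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Ent}{Ent}

\title{Rectifiability of $\CD(K,N)$ spaces of analytic dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
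We investigate the infinitesimal structure of $\CD(K,N)$ spaces that are not assumed to be infinitesimally Hilbertian, non-branching or non-collapsed.

We prove that:
\begin{itemize}
\item[-] for every finite $N$, Cheeger charts of dimension at most two are rectifiable and have a unique, normed, tangent at almost every point. In particular, every $\CD(K,N)$ space of Hausdorff dimension less than three is rectifiable;
\item[-] for charts of any dimension $n$, a blow-up at a generic point is a normed space as soon as its volume grows at most with exponent $n$.
\end{itemize}
No condition is imposed on the norms of the cotangent spaces.
\end{abstract}

\textbf{Keywords}: curvature-dimension condition, rectifiability, Sobolev space.\\

\textbf{MSC2020}: 53C23, 46E36, 28A75
\tableofcontents

\section{Introduction}
A metric measure space $(X,\sfd,\mm)$ satisfying the curvature-dimension condition $\CD(K,N)$ (\cite{LV}, \cite{Sturm}) is locally doubling and supports a Poincar\'e inequality \cite{Raj}. By Cheeger's theorem \cite{Ch} it is covered, up to a negligible set, by charts $(U,\phi)$, with $\phi:X\to\R^n$, in which Lipschitz functions can be differentiated. The number $n$ is the analytic dimension of the chart, and the minimal weak upper gradient provides a norm $\|\cdot\|_x$ on $\R^n$ for a.e.\ $x\in U$. One would like to know whether this calculus sees the whole infinitesimal geometry, that is, whether
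\[
\sfd(x,y)=\|\phi(y)-\phi(x)\|_x+o(\sfd(x,y))\qquad\text{as }y\to x,\text{ for a.e.\ }x\in U.
\]
A positive answer would give the rectifiability of $\CD(K,N)$ spaces, which is a long-standing open problem. Doubling and Poincar\'e are not enough, and neither is the measure contraction property $\MCP$. Indeed, the Heisenberg group has all three \cite{Ju}, while its analytic dimension is 2 and its Hausdorff dimension is 4.

For $\RCD(K,N)$ spaces the problem was solved in \cite{MN}, starting from the splitting theorem \cite{GiS}. Both the splitting theorem and the cone rigidity theorem \cite{DPG} recover a distance from the structure of Sobolev functions on a product. That structure was described, for products and warped products with an interval, by Gigli and Han in \cite{GH}. Without infinitesimal Hilbertianity the splitting theorem fails, and there is no product to start from.

Rectifiability results for such spaces were obtained in \cite{MMR}. There it is assumed that tangents are a.e.\ unique and that $\mm$ has positive and finite $Q$-dimensional densities, with either $Q<5$ or $Q=N$. In the non-collapsed case $Q=N$, where $\MCP$ suffices, the uniqueness assumption has recently been removed in \cite{Li}.

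\bigskip

Our main result, Theorem \ref{thm:main}, gives a positive answer whenever $n\le2$, with no further hypothesis. The parameter $N$ is arbitrary, nothing is assumed about tangents or densities, geodesics may branch, and the norms may be neither smooth nor strictly convex. As a consequence, every $\CD(K,N)$ space of Hausdorff dimension less than 3 is rectifiable.

\medskip

Our second result, Theorem \ref{thm:flat}, holds for every $n$. It reduces the problem to a bound, with any constant, on the volume growth of blow-ups. We are not able to prove this bound for $n\ge3$, so the general problem is not settled here.

\bigskip

The proof of the growth bound is related to the question studied in \cite{GH}. On a product with an interval, control of the two partial derivatives gives control of the gradient. Here we have to build a function whose two partial derivatives in the chart are both small, on a space which has no product structure. A Heintze--Karcher inequality allows us to make one derivative small while controlling the other. The control is expressed through a Bregman divergence of the norm, which can be very degenerate. For most norms we overcome this by averaging over directions, which produces quadratic estimates. The remaining norms have corners and require a different argument.

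Our proof of the Heintze--Karcher inequality follows the strategy used for $\RCD$ spaces in \cite{MS} and \cite{GMSe}, where Laplacian bounds are propagated by the Hopf--Lax formula. That propagation relies on the linear heat flow. We replace it with a two-point maximum principle, deduced from the convexity of the entropy in the spirit of \cite{GiM} and of the five gradients inequality of \cite{DMSV}.

\section{Preliminaries}
\subsection{Metric measure spaces}
Metric measure spaces are complete, separable and not reduced to a point. Their measures have full support and are finite on bounded sets. We fix $N\in(1,\infty)$.

A $\CD(K,N)$ space is proper and geodesic and satisfies the Bishop--Gromov inequality. Pointed measured Gromov--Hausdorff limits of $\CD(K_j,N)$ spaces with $K_j\to0$ are $\CD(0,N)$ (\cite{Sturm}, \cite{LV}, \cite{GMS}). In a $\CD(0,N)$ space, two compactly supported probability measures with bounded densities are joined by an optimal plan $\pi$ on geodesics, for the cost $\sfd^2$, such that $\mu_s=(e_s)_\sharp\pi$ satisfies
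\begin{equation}\label{eq:ent}
\Ent(\mu_s)\le(1-s)\Ent(\mu_0)+s\Ent(\mu_1),\qquad\Ent(\rho\mm):=\int\rho\log\rho\,\d\mm .
\end{equation}
By \cite{Raj}, $\CD(K,N)$ spaces support a local $(1,1)$-Poincar\'e inequality and satisfy $\MCP(K,N)$ in the sense of \cite{Oh}. We use the latter in the following form.

\begin{lemma}\label{le:mcp}
Let $X$ be a $\CD(0,N)$ space, $F\subset X$ closed and non-empty, and $A\subset X$ bounded and Borel. There is a measure $\Pi$ on geodesics $\gamma$ joining $\gamma_0$ to a nearest point $\gamma_1$ of $F$ such that
\[
(e_0)_\sharp\Pi=\mm|_A,\qquad(e_\theta)_\sharp\Pi\le(1-\theta)^{-N}\mm\quad\forall\theta\in[0,1).
\]
In a $\CD(K,N)$ space the same holds up to a factor which tends to $1$ as $K\sup_A\sfd^2(\cdot,F)\to0$.
\end{lemma}
\begin{proof}
If $F$ is a point this is $\MCP$. If $F$ is finite, order it and partition $X$ according to the first nearest point of $F$. A geodesic from a point to the centre of its cell stays in that cell, so the plans of the cells can be added. The general case follows by approximation and compactness.
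\end{proof}

\subsection{Sobolev and BV functions}
We write $\Lip_c(\Omega)$ for the Lipschitz functions with compact support in $\Omega$, and we often omit $\d\mm$ from integrals. Let $f$ be Lipschitz on a $\CD(K,N)$ space. Its minimal weak upper gradient $|\D f|$ equals the local Lipschitz constant $\lip f$ a.e.\ \cite{Ch}, and is a.e.\ bounded by the ascending slope. It is local and lower semicontinuous. If $f$ has compact support, it is the $L^2$-limit of Lipschitz functions whose asymptotic Lipschitz constants converge to $|\D f|$ in $L^2$ (\cite{AGS1}, \cite{AGS2}).

In an unbounded $\CD(0,N)$ space, the Sobolev inequality \cite{HK} gives, for every ball $B$ of radius $R$,
\begin{equation}\label{eq:sob}
\int|h|\le C(N)\,R\,\Big(\frac{\mm(\{h\ne0\})}{\mm(B)}\Big)^{1/N}\int|\D h|,\qquad\forall h\in\Lip_c(B).
\end{equation}
Total variation and perimeter $P$ are defined by $L^1$-relaxation. We use their lower semicontinuity and submodularity, the compactness theorem and the coarea formula \cite{Mi}.

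\subsection{Charts}
An $n$-dimensional chart consists of a Borel set $U$ of positive measure and a Lipschitz map $\phi:X\to\R^n$ with the following property. For every Lipschitz $f$ and a.e.\ $x\in U$ there is a unique covector $\d f(x)$ with $\lip(f-\d f(x)\circ\phi)(x)=0$. We denote by $V_x=(\R^n,\|\cdot\|_x)$ the normed space whose dual norm is $p\mapsto\lip(p\circ\phi)(x)$. A norm and its dual are denoted by the same symbol.

A 1-Lipschitz map $\phi$ from a metric space $Y$ to a normed space $V$ is a \emph{submetry} if for all $y\in Y$ and $q\in V$ there is $y'\in\phi^{-1}(q)$ with $\sfd(y,y')=\|\phi(y)-q\|$. A \emph{blow-up} at $x$ is a pointed measured limit of $(X,\sfd/r,\mm/\mm(B_r(x)),x)$ along a sequence $r\downarrow0$, together with a limit of $(\phi-\phi(x))/r$.

\begin{theorem}\label{thm:known}
A $\CD(K,N)$ space is covered by countably many charts up to a negligible set \cite{Ch}. For every chart $(U,\phi)$ the following hold.
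\begin{itemize}
\item[a)] For a.e.\ $x\in U$, every blow-up of $\phi$ at $x$ is a submetry onto $V_x$ \cite{CKS}.
\item[b)] For $f$ Lipschitz and a.e.\ $x$ we have $\int_{B_r(x)}(|\D(f+g)|^2-|\D f|^2)\ge-o(\mm(B_r(x)))$ as $r\downarrow0$, uniformly in $g\in\Lip_c(B_r(x))$ \cite[Theorem 3.7]{Ch}.
\item[c)] $\phi_\sharp(\mm|_U)\ll\mathcal L^n$ \cite{DMR}.
\end{itemize}
\end{theorem}
By a), at a.e.\ point $x$ with $\lip f(x)>0$, every blow-up of a Lipschitz function $f$ is $\lip f(x)$ times a submetry onto $\R$.

\section{The results}
\subsection{Calculus on blow-ups}
Fix an $n$-dimensional normed space $V$. A priori, a blow-up may have larger analytic dimension than the original space. We therefore keep track of the approximating sequence.

\begin{definition}[$V$-limit]
A pointed space $(Y,\sfd,\mm,o)$, with a submetry $\phi:Y\to V$ such that $\phi(o)=0$, is a $V$-limit if it is the limit of $\CD(K_j,N)$ spaces $(X_j,\sfd_j,\mm_j,o_j)$, $K_j\to0$, having charts $(U_j,\phi_j)$ such that:
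\begin{itemize}
\item[i)] the $\phi_j$ are equi-Lipschitz and converge locally uniformly to $\phi$;
\item[ii)] $\mm_j(B_R(o_j)\setminus U_j)\to0$ for every $R$, and the norms $\|\cdot\|_x$ converge to that of $V$ uniformly in $x\in U_j$;
\item[iii)] for every $R$ we have $\int_{U_j}\d f\,\d\mm_j\to0$, uniformly among $1$-Lipschitz $f\in\Lip_c(B_R(o_j))$.
\end{itemize}
\end{definition}
This notion is preserved by rescaling the distance or the measure and by moving the base point.

We call $(\ell,v)\in V^*\times V$ a \emph{dual pair} if $\|\ell\|=\|v\|=\ell(v)=1$. It is \emph{exposed} if $v$ is determined by $\ell$, that is, if the dual norm is differentiable at $\ell$. The vectors $v$ of exposed pairs span $V$.

\begin{proposition}\label{prop:blow}
Let $(U,\phi)$ be a chart of a $\CD(K,N)$ space. For a.e.\ $x\in U$, every blow-up at $x$ is a $V_x$-limit.
\end{proposition}
\begin{proof}
Let $x$ be a density point of $U$ at which the norm is approximately continuous, Theorem \ref{thm:known} a) holds, and b) holds for all $\ell\circ\phi$ with $\ell$ rational. Then i) and ii) hold for suitable $U_j\subset U$. By b) and continuity in $\ell$, for every $\ell$, every $|s|\le1$ and $f$ as in iii) we have
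\[
\int_{U_j}\big(\|\ell+s\,\d f\|^2-\|\ell\|^2\big)\,\d\mm_j\ge-o(1).
\]
If $(\ell,v)$ is exposed, the integrand is $2s\,\d f(v)+o(s)$. Letting $j\to\infty$ and then $s\to0^\pm$ gives iii).
\end{proof}

Until Section \ref{se:rect}, $Y$ is a $V$-limit with $\mm(B_1(o))=1$. Constants $c,C>0$ depend only on $N$ and $V$.

A \emph{lift} of a Lipschitz function $f$ on $Y$ is an equi-Lipschitz sequence $f_j:X_j\to\R$ converging locally uniformly to $f$. By McShane's theorem, $f$ has a lift with the same Lipschitz constant. Compactly supported functions are lifted with uniformly bounded supports. Functions and sets built from lifted functions are lifted by the same formulas. We fix a non-principal ultrafilter and, taking limits along it, we write
\[
\int^*_A\Psi(\d f):=\lim_j\int_{A_j\cap U_j}\Psi(\d f_j)\,\d\mm_j .
\]
Pointwise inequalities involving $\d f$ are meant a.e.\ on $U_j$, up to an error which is uniformly infinitesimal in $j$. These quantities depend on the lift. Finally, $\partial f\in L^\infty(Y;V^*)$ is defined by $\int\chi\,\partial f=\int^*\chi\,\d f$ for all $\chi\in\Lip_c(Y)$.

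\begin{lemma}\label{le:calc}
Let $f$ be Lipschitz on $Y$.
\begin{itemize}
\item[a)] $\partial f$ does not depend on the lift. We have $\partial(\ell\circ\phi)=\ell$ and $\|\partial f\|\le|\D f|$ a.e., and $\int\partial f=0$ if $f\in\Lip_c(Y)$.
\item[b)] $\int\chi|\D f|\le\int^*\chi\|\d f\|$ for every lift and every $0\le\chi\in\Lip_c(Y)$.
\item[c)] The total variation measure of $f$ is $|\D f|\mm$.
\end{itemize}
\end{lemma}
Semicontinuity results related to b) can be found in \cite{GMS} and \cite{NRV}.
\begin{proof}
a) By iii), $\int\partial f=0$ for compactly supported $f$, and $\int^*\chi\,\d f=-\int^*f\,\d\chi$ for every $f$. Hence $\partial f$ is independent of the lift, it only depends on $f$ locally, and $\partial$ is closed under $L^2$-convergence. Lifting the restrictions of $f$ to small balls, we see that $\|\partial f\|$ is bounded by the asymptotic Lipschitz constant. Density in energy then gives $\|\partial f\|\le|\D f|$.

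b) Let $\mu$ be the weak limit of $\lip f_j\,\mm_j$, which is also that of $\|\d f_j\|\mm_j|_{U_j}$. Take $y$ at which $\mu$ is differentiable with respect to $\mm$, $\alpha:=\lip f(y)>0$, and all blow-ups of $f/\alpha$ are submetries. Put $F:=\{f\le f(y)-2\alpha r\}$. Up to errors $o(r)$, the function $f$ is $\alpha$-Lipschitz on $B_{10r}(y)$, and $\sfd(\cdot,F)=2r+(f-f(y))/\alpha$ on $B_r(y)$. So, for fixed $\theta\in(0,1)$, every shortest geodesic $\gamma$ from a point of $B_r(y)$ to $F$ has length at most $4r$ and satisfies
\begin{equation}\label{eq:drop}
\frac{f(\gamma_0)-f(\gamma_\theta)}{\sfd(\gamma_0,\gamma_1)}\ge\alpha\theta-o(1)\qquad\text{as }r\downarrow0 .
\end{equation}
For fixed $r$ and large $j$ the same is true of $f_j$ in $X_j$, and there the left-hand side is at most $\int_0^\theta\lip f_j(\gamma_s)\,\d s$. Integrating with respect to the plan of Lemma \ref{le:mcp} and passing to the limit, we get
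\[
(\alpha-o(1))\,\mm(B_r(y))\le(1-\theta)^{-N}\mu\big(\bar B_{(1+4\theta)r}(y)\big).
\]
Letting $r\downarrow0$ and then $\theta\downarrow0$, and using Bishop--Gromov, we obtain $\alpha\le\frac{\d\mu}{\d\mm}(y)$.

c) Argue in the same way for locally Lipschitz $f_j\to f$ in $L^1_{loc}(Y)$, now with the plan associated to $F$ in $Y$. Its marginals at times $0$ and $\theta$ have bounded densities, so the integral of the left-hand side of \eqref{eq:drop} is the limit of the corresponding integrals for $f_j$.
\end{proof}

\subsection{From volume growth to flatness}
Let $(\ell,v)$ be exposed and put $b:=\ell\circ\phi$. For $A\subset Y$ compact and $t>0$ define
\[
A+tv:=\{z\in Y:\ \sfd(y,z)=t\text{ and }\phi(z)=\phi(y)+tv\text{ for some }y\in A\}.
\]
A shortest geodesic to $\{b\ge L\}$ projects to a segment of direction $v$. Hence Lemma \ref{le:mcp}, with $\theta=t/L$ and $L\to\infty$, gives
\begin{equation}\label{eq:transl}
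\mm(A+tv)\ge\mm(A).
\end{equation}
The last step of the next proof uses, as \cite{CH} does, that the constant in Lemma \ref{le:mcp} tends to 1 as $\theta\downarrow0$.

\begin{theorem}\label{thm:flat}
Assume that for some $C_0$ the $V$-limit $Y$ satisfies
\begin{equation}\label{eq:growth}
\mm(B_{Tr}(y))\le C_0T^n\,\mm(B_r(y)),\qquad\forall y\in Y,\ r>0,\ T\ge1 .
\end{equation}
Then $\phi:Y\to V$ is an isometry and $\phi_\sharp\mm$ is a multiple of $\mathcal L^n$.
\end{theorem}
\begin{proof}
\textbf{Step 1: the fibres are finite.} The number $\Theta:=\limsup_{R\to\infty}R^{-n}\mm(B_R(y))$ does not depend on $y$, and \eqref{eq:growth} gives $\mm(B_r(y))\ge\Theta r^n/C_0$. Let $A$ be compact, with $\phi(A)$ contained in a ball of radius $r$. For large $R$, iterating \eqref{eq:transl} along a basis produces $c(R/r)^n$ disjoint subsets of $B_R(o)$, each of measure at least $\mm(A)$. So $\mm(A)\le C\Theta r^n$, and in particular $\Theta>0$. Taking for $A$ a union of small disjoint balls centred on one fibre, we see that the cardinality of the fibres is bounded.

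\textbf{Step 2: sheets.} Let $O\subset V$ be the set where this cardinality takes its maximum $k$. Let $y_1,\dots,y_k$ be the fibre over $p\in O$. For $q$ near $p$, each ball $\bar B_{\|q-p\|}(y_i)$ contains a point $\sigma_i(q)$ over $q$, and by maximality there are no other points over $q$. The submetry property at $\sigma_i(q)$ shows that $\sigma_i$ is isometric near $p$. Thus $O$ is open and $\phi$ is a locally isometric covering over it. Over a convex open subset of $O$ the sheets are isometric copies of that subset. By \eqref{eq:transl}, applied to $\pm v$, the measure on each sheet is locally translation invariant, and so is a positive multiple of $\mathcal L^n$. Since $Y$ is connected, it remains to show that $O=V$.

\textbf{Step 3: sheets do not meet.} Suppose that $O\ne V$. Up to a translation, there is an open Euclidean ball $D\subset O$ with $0\in\bar D\setminus O$. Two sheets $\sigma_1,\sigma_2:D\to Y$ then have the same limit $z$ at $0$. Choose an exposed pair and numbers $R>0$, $\eta\in(0,1/20)$ such that $D$ contains the closed balls $\bar B_{10\eta s}(-sv)$ for $0<s\le3R$. Put
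\[
F:=\sigma_1\big(\{q-2Rv:\ q\in\ker\ell,\ \|q\|\le\eta R\}\big),\qquad e:=\sfd(\cdot,F)-b-2R\ge0,\qquad Z:=\{e=0\}.
\]
Note that $z\in Z$. A unit speed shortest path $\gamma$ to $F$ satisfies $b(\gamma_0)-b(\gamma_s)\ge s-e(\gamma_0)$. If it starts in $Z$, it stays in $Z$ and projects to a segment of direction $-v$. In particular, the points of $Z$ over $D$ lie on the first sheet.

If instead $\gamma$ starts in $B_\delta(z)$, then $e(\gamma_0)\le2\delta$. Since the pair is exposed, compactness gives $C_\eta$ such that $\|q-sv\|\le\eta s+C_\eta(s-\ell(q))$ whenever $\|q\|\le s$. So there is $L\ge1/\eta$, independent of $\delta$, such that
\[
\|\phi(\gamma_s)+sv\|\le2\eta s\qquad\text{for }s\ge L\delta/2 .
\]
For small $\delta$ this part of $\gamma$ lies over $D$ and ends on $F$. Therefore it lies on the first sheet.

Consider the cylinder $Q:=\{q+sv:\ q\in\ker\ell,\ \|q\|\le5\eta L\delta,\ |s|\le3\delta\}$ and the disjoint union
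\[
A:=\big(Z\cap\phi^{-1}(Q)\big)\cup\sigma_2\big(\bar B_{\eta\delta}(-\delta v/2)\big).
\]
Let $w$ be the density of the first sheet. For small $\delta$ the first part of $A$ contains $\sigma_1(Q-Rv)+Rv$. Hence $\mm(A)\ge w\mathcal L^n(Q)+c'\delta^n$, with $c'>0$ independent of $\delta$.

Apply Lemma \ref{le:mcp} with $\theta=L\delta/(2R)$, so that each point of $A$ moves by $L\delta+O(\delta^2)$. By the above it lands on the first sheet, over an $O(\delta^2)$-neighbourhood of $Q-L\delta v$. Thus
\[
(1-\theta)^N\mm(A)\le w\mathcal L^n(Q)+O(\delta^{n+1}).
\]
This gives $c'\delta^n\le O(\delta^{n+1})$, which is false for small $\delta$.
\end{proof}

Since $V$-limits can be rescaled and recentred, \eqref{eq:sob} shows that \eqref{eq:growth} holds for all of them once the following is known. On every normalized $V$-limit and for every $T\ge C$ there is a non-zero $h\ge0$ with
\begin{equation}\label{eq:goal}
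h\in\Lip_c(B_{CT}(o)),\qquad\mm(\{h>0\})\le CT^n,\qquad\int|\D h|\le\frac CT\int h .
\end{equation}

\subsection{A Heintze--Karcher inequality}
In this section $n$ is still arbitrary. We use a variational notion of Laplacian bound which includes a gradient constraint, so that no regularity theory is needed. Fix $L\ge2$.

\begin{definition}
Let $f$ be Lipschitz with $|\D f|\le L$, let $\Omega\subset Y$ be open and let $a\in\R$. We write $\Delta f\ge a$ in $\Omega$ if
\[
\frac12\int\big(|\D(f-\eta)|^2-|\D f|^2\big)\ge a\int\eta\qquad\text{for all }0\le\eta\in\Lip_c(\Omega)\text{ with }|\D(f-\eta)|\le L .
\]
\end{definition}

\begin{lemma}\label{le:obst}
Let $u$ be $1$-Lipschitz with $|\D u|=1$ a.e.\ in $\Omega$. Assume that some $0\le\eta\in\Lip_c(\Omega)$ satisfies $\int(|\D(u+\eta)|-|\D u|)<-a\int\eta$. Then there is a non-zero Lipschitz $\eta'$, with $0\le\eta'\le\eta$, such that $\Delta(u+\eta')\ge a$ in $\{\eta'>0\}$.
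\end{lemma}
\begin{proof}
Minimize $\frac12\int(|\D(u+\eta')|^2-|\D u|^2)+a\int\eta'$ under the constraints $0\le\eta'\le\eta$ and $|\D(u+\eta')|\le L$. The competitors are equi-Lipschitz by the Poincar\'e inequality, so a minimizer exists. By convexity and the identity $\frac12(x^2-1)=x-1+\frac12(x-1)^2$, the value at $s\eta$ is negative for small $s>0$. Hence the minimizer is not zero. Small multiples of any test function for $\Delta(u+\eta')\ge a$ can be subtracted from $\eta'$, and convexity gives the claim.
\end{proof}

\begin{lemma}[Two-point maximum principle]\label{le:two}
Let $\Omega_1,\Omega_2$ be bounded open sets with $0<r\le\sfd\le Lr$ on $\bar\Omega_1\times\bar\Omega_2$, and let $\Delta f_i\ge a_i$ in $\Omega_i$. Assume that the maximum of $f_1(x)+f_2(y)-\sfd(x,y)$ over $\bar\Omega_1\times\bar\Omega_2$ is attained only in $\Omega_1\times\Omega_2$. Then $a_1+a_2\le0$.
\end{lemma}
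\begin{proof}
\textbf{Step 1: regularization.} Let $t$ be the distance between the points of a maximizing pair and put $\mathsf c:=\sfd^2/(2t)$. We have $\sfd\le\mathsf c+t/2$, with equality at distance $t$. So the set $Z$ of maximizers of $f_1(x)+f_2(y)-\mathsf c(x,y)$ is a compact subset of $\Omega_1\times\Omega_2$. Pick $\theta_i\in\Lip_c(\Omega_i)$ with values in $[0,1]$, equal to 1 on an open neighbourhood $O_i$ of the $i$-th projection of $Z$. Let $S_i:=\supp\theta_i$. For $\kappa>0$, minimize
\[
\sum_{i=1,2}\kappa\log\int e^{(f_i-\varphi_i)/\kappa}\theta_i^2\,\d\mm
\]
among continuous $\varphi_i$ with $\varphi_1(x)+\varphi_2(y)\le\mathsf c(x,y)$ on $S_1\times S_2$. By Arzel\`a--Ascoli there is a minimizer in which each function is the $\mathsf c$-transform of the other. This extends both functions to $Y$, with local Lipschitz bounds independent of $\kappa$.

Let $u_i$ be $f_i-\varphi_i$ plus the constant for which $\rho_i:=\theta_i^2e^{u_i/\kappa}$ is a probability density. Differentiating along segments of admissible pairs shows that $(\varphi_1,\varphi_2)$ solves the dual Kantorovich problem for $(\rho_1\mm,\rho_2\mm)$. So, for a constant $M_\kappa$,
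\begin{equation}\label{eq:dual}
f_1(x)+f_2(y)-\mathsf c(x,y)\le M_\kappa+u_1(x)+u_2(y)\qquad\text{on }S_1\times S_2,
\end{equation}
with equality on the support of every optimal plan.

\textbf{Step 2: localization.} Along a sequence $\kappa\downarrow0$ we have $u_i\to\bar u_i$ uniformly on $S_i$, with $\max\bar u_i=0$. Suppose that $\bar u_1(x)=0$ and let $\delta>0$. The $\rho_1$-mass of $B_\delta(x)$ is at least $e^{-o(1)/\kappa}$, which exceeds the $\rho_2$-mass of $\{\bar u_2<-\delta\}$. Hence equality in \eqref{eq:dual} holds somewhere in $B_\delta(x)\times\{\bar u_2\ge-\delta\}$. At that point the left-hand side is within $O(\delta)+o(1)$ of its maximum. It follows that $x$ belongs to the projection of $Z$.

The same argument applies to $\bar u_2$. Thus there is $\delta>0$ such that, for small $\kappa$ in our sequence, $e^{u_i/\kappa}\le\tau:=e^{-\delta/\kappa}$ on $S_i\setminus O_i$.

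\textbf{Step 3: the derivative of the entropy.} Let $\pi$ join $\mu_0=\rho_1\mm$ to $\mu_1=\rho_2\mm$ and satisfy \eqref{eq:ent}. We drop the index 1. On a ball containing all the geodesics, the function $\tilde\rho:=(\theta^2+s^2)e^{u/\kappa}\ge\rho$ has integral $1+O(s^2)$. So $\Ent(\mu_s)\ge\int\log\tilde\rho\,\d\mu_s-O(s^2)$, and
\[
\Ent(\mu_s)-\Ent(\mu_0)\ge\int\Big(\frac{u(\gamma_s)-u(\gamma_0)}\kappa+\log\frac{\theta^2(\gamma_s)+s^2}{\theta^2(\gamma_0)+s^2}\Big)\d\pi(\gamma)-O(s^2).
\]
Here and below $C'$ is independent of $\kappa$ and $s$. The logarithm is at least $-C's/\theta(\gamma_0)$, and it vanishes for small $s$ if $\gamma_0\in O$.

Write $l:=\sfd(\gamma_0,\gamma_1)$. The function $\varphi-\mathsf c(\cdot,\gamma_1)$ is maximal at $\gamma_0$. Therefore, for $\pi$-a.e.\ $\gamma$, we have $|\D\varphi|(\gamma_0)\le l/t\le L$ and
\[
\liminf_{s\downarrow0}\frac{u(\gamma_s)-u(\gamma_0)}s\ge\frac{l^2}t-l|\D f|(\gamma_0)\ge\frac t2\big(|\D\varphi|^2-|\D f|^2\big)(\gamma_0).
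\]
By Fatou's lemma,
\begin{equation}\label{eq:der}
\liminf_{s\downarrow0}\frac{\Ent(\mu_s)-\Ent(\mu_0)}s\ge\frac t{2\kappa}\int\big(|\D\varphi|^2-|\D f|^2\big)\rho-C'\tau .
\end{equation}

\textbf{Step 4: conclusion.} Let $\eta:=s(\rho-\tau)_+$ with $s$ small. On $\{\rho>\tau\}\subset O$ we have
\[
|\D(f-\eta)|\le(1-s\rho/\kappa)|\D f|+(s\rho/\kappa)|\D\varphi|\le L .
\]
So $\eta$ is an admissible test function, and the convexity of the square gives
\[
\frac1{2\kappa}\int_{\{\rho>\tau\}}\big(|\D\varphi|^2-|\D f|^2\big)\rho\ge a_1\int(\rho-\tau)_+ .
\]
Thus the right-hand side of \eqref{eq:der} is at least $ta_1-C'\tau/\kappa$. The same estimate holds at the other endpoint, with $a_2$. By \eqref{eq:ent} the two lower limits have non-positive sum. We conclude by letting $\kappa\downarrow0$.
\end{proof}

Now fix any dual pair $(\ell,v)$ and put $b:=\ell\circ\phi$ and $H_a:=\{b\le a\}$. For $\eta\in\Lip_c(Y)$ we have $\int(|\D(b+\eta)|-1)\ge\int\partial\eta(v)=0$. So $b$ has least gradient, and the sets $H_a$ minimize the perimeter \cite[Lemma 3.6]{HKLS}. For $E\supset H_a$ with $E\setminus H_a$ bounded, and a large ball $B$, we put
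\[
\exc(E):=P(E,B)-P(H_a,B)\ge0 .
\]
By Lemma \ref{le:calc} c) and the coarea formula, every $0\le f\in\Lip_c(Y)$ satisfies
\begin{equation}\label{eq:coarea}
\mathcal E(f):=\int\big(|\D(b-f)|-1\big)=\int_\R\exc(\{b-f\le a\})\,\d a .
\end{equation}
For $\Lambda\ge0$ we say that $E$ is \emph{$\Lambda$-minimal} if it minimizes $\exc(E')-\Lambda\mm(E'\setminus H_a)$ among the sets $E'$ with $H_a\subset E'\subset E$.

\begin{proposition}\label{prop:lap}
Let $E$ be $\Lambda$-minimal, $A:=\supp(\mm|_E)$ and $u:=\sfd(\cdot,A)$. Then
\[
\int\big(|\D(u+\eta)|-|\D u|\big)\ge-\Lambda\int\eta
\]
for every $0\le\eta\in\Lip_c(Y)$ which vanishes outside $\Omega:=\{0<u<b-a\}$.
\end{proposition}
\begin{proof}
Approximating $\eta$ by $(\eta-\delta)_+$, we may assume that $S:=\supp\eta\subset\Omega$. Suppose that the inequality fails. Then it also fails for some $\Lambda'>\Lambda$. Put $r:=\frac12\min_Su$ and choose $L$ with $Lr\ge\max_Su+r+{\rm diam}\,S$. Lemma \ref{le:obst} gives $f_1=u+\eta'$ with $\Delta f_1\ge\Lambda'$ in $\Omega_1:=\{\eta'>0\}$. Put $M:=\max\eta'$ and
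\[
\psi(y):=\max_{x\in\bar\Omega_1}\big(f_1(x)-\sfd(x,y)\big),\qquad W:=\{u<\delta,\ \psi>M-\delta\}.
\]
Here $\delta>0$ is smaller than $r$, $M/2$ and $\min_S(b-a-u)$. Then $W\cap H_a=\emptyset$, we have $r\le\sfd\le Lr$ on $\bar\Omega_1\times\bar W$, and $|\D\psi|=1$ in $W$. If $x$ realizes $\psi(y)$ for some $y\in W$, then $\eta'(x)\ge\psi(y)-u(y)>0$, so that $x\in\Omega_1$.

Let $\Lambda<\Lambda''<\Lambda'$. We claim that
\begin{equation}\label{eq:barrier}
\int\big(|\D(\zeta-\psi)|-|\D\psi|\big)\ge\Lambda''\int\zeta,\qquad\forall\,0\le\zeta\in\Lip_c(W).
\end{equation}
Otherwise Lemma \ref{le:obst} gives $f_2=\zeta'-\psi$ with $\Delta f_2\ge-\Lambda''$ in $\Omega_2:=\{\zeta'>0\}$. The maximum of $f_1(x)+f_2(y)-\sfd(x,y)$ over $\bar\Omega_1\times\bar\Omega_2$ is $\max\zeta'$, and it is attained only in $\Omega_1\times\Omega_2$. This contradicts Lemma \ref{le:two}.

If $\mathsf T$ is a truncation to an interval, then $|\D f|=|\D\mathsf Tf|+|\D(f-\mathsf Tf)|$ for Lipschitz $f$. Hence, by the triangle inequality and homogeneity, \eqref{eq:barrier} remains true if $-\psi$ is replaced by
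\[
\sigma:=0\vee\tfrac2\delta(M-\psi)\wedge1 .
\]
By relaxation it then extends to non-negative BV functions $\zeta$ with compact support in $W$. Take $\zeta:=(1_E-\sigma)_+$. We have $\int\zeta>0$, because $\sigma$ vanishes at any point of $A$ nearest to a maximum point of $\eta'$.

Since $\sigma+\zeta=1_E\vee\sigma$, submodularity shows that the total variation of $1_E\wedge\sigma=1_E-\zeta$ in a large ball $B$ is at most $P(E,B)-\Lambda''\int\zeta$. This function lies between $1_{H_a}$ and $1_E$. By the coarea formula, one of its superlevel sets contradicts the minimality of $E$.
\end{proof}

Let $A\supset H_a$ be closed with $A\setminus H_a$ bounded, and put
\[
u:=\sfd(\cdot,A),\qquad\mathcal V(t):=\mm(\{u\le t<b-a\}).
\]
For $0\le s<t$, let $\mathsf T$ be the truncation to $[s,t]$. The function $\mathsf T(b-a)-\mathsf Tu$ has compact support and integral $\int_s^t\mathcal V$. Its derivative $\partial$ has zero integral, which reads
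\begin{equation}\label{eq:vol}
\mathcal V(t)-\mathcal V(s)=\int_{\{s<u\le t\}}\big(1-\partial u(v)\big)\ge0 .
\end{equation}

\begin{proposition}[Heintze--Karcher inequality]\label{prop:hk}
Let $E,A,u$ be as in Proposition \ref{prop:lap} and let $s\ge0$. Assume that there is a Lipschitz function $\tilde u$ such that $|\D\tilde u|=\partial\tilde u(v)$ a.e., $\tilde u\le s$ on $A$, and $u\le\tilde u\le b-a$ outside $A$. Then $\mathcal V(t)\le e^{\Lambda(t-s)}\mathcal V(s)$ for all $t>s$.
\end{proposition}
\begin{proof}
The function $\eta:=\mathsf T\tilde u-\mathsf Tu$ is admissible in Proposition \ref{prop:lap}, and $\int\eta\le\int_s^t\mathcal V$. Since $|\D(u+\eta)|-|\D u|\le|\D\mathsf T\tilde u|-|\D\mathsf Tu|$ and $\int\partial\eta=0$, we get
\[
\mathcal V(t)-\mathcal V(s)=\int\big(|\D\mathsf Tu|-\partial\mathsf Tu(v)\big)=\int\big(|\D\mathsf Tu|-|\D\mathsf T\tilde u|\big)\le\Lambda\int_s^t\mathcal V .
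\]
We conclude by Gronwall's lemma.
\end{proof}

The next statement says that a bump with small energy can be prolonged in the direction $v$ for a length of order $1/\Lambda$.

\begin{proposition}[Extension]\label{prop:ext}
Let $M,\Lambda>0$, $R\ge1$ and $\eps\in(0,\frac14]$. Let $g,\vartheta\in\Lip_c(Y)$ be non-negative, with $g\le1$, $|b|\le R$ on $\supp g$, and $\vartheta\ge1$ on the closed $2\eps$-neighbourhood of $\supp g$. Assume that
\[
\int g\ge\frac MR,\qquad\int|\D\vartheta|\le M,\qquad\mathcal E(\eps g)\le\frac{\Lambda\eps M}{2R}.
\]
Then there is a function $G$ such that $b-\eps G$ is $1$-Lipschitz and the following hold. On $\{b\ge R+1\}$ we have $0\le G\le1$, with $G=0$ where $\sfd(\cdot,\supp g)>b+R+1$. Moreover, put $\kappa:=1/(16R^2)$ and let $S=\{s\le b\le t\}$ with $R+1\le s\le t-1$. Then
\[
\int_SG\le2e^{2\Lambda t}M(t-s),\qquad\int_S(G-\kappa)_+\ge\kappa M(t-s),\qquad\int_S\partial G(v)\le(e^{2\Lambda t}-1)M .
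\]
\end{proposition}
\begin{proof}
For Lipschitz $\chi:\R\to[0,1]$ we have $\int\chi'(b)\vartheta=-\int\chi(b)\,\partial\vartheta(v)\le M$. Hence
\begin{equation}\label{eq:slab}
b_\sharp(\vartheta\mm)\le M\mathcal L^1 .
\end{equation}
The set $E_a:=\{b-\eps g\le a\}$ equals $H_a$ unless $-R-\eps\le a\le R$, and $\int\mm(E_a\setminus H_a)\,\d a=\eps\int g$. By \eqref{eq:coarea}, some such $a$ satisfies
\[
\Lambda\mm(E_a\setminus H_a)-\exc(E_a)\ge\Lambda\eps M/(6R^2).
\]
Let $E$ minimize $\exc(E)-\Lambda\mm(E\setminus H_a)$ among sets between $H_a$ and $E_a$. It is $\Lambda$-minimal. Define $A,u,\mathcal V$ as above, and put $G:=(b-a-u)/\eps$. The pointwise claims follow from $H_a\subset A\subset H_{a+\eps}$ and $A\setminus H_a\subset\supp g$.

Since $\exc(E)\ge0$, we have $\mathcal V(0)\ge\eps M/(6R^2)$. By \eqref{eq:slab}, $\mathcal V(2\eps)\le\eps M$. Proposition \ref{prop:hk} with $\tilde u=b-a$ gives $\mathcal V(2t)\le e^{2\Lambda t}\mathcal V(2\eps)$. The first inequality now follows from $\eps\int_SG\le\int_{s-a-\eps}^{t-a}\mathcal V$. The third follows from \eqref{eq:vol}, because $\eps\,\partial G(v)=1-\partial u(v)$ and $S\subset\{2\eps<u\le2t\}$.

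For the second, apply \eqref{eq:vol} to $A\cup H_{a+\kappa\eps}$ at the level $a+\kappa\eps$, and use \eqref{eq:slab}. This gives
\[
\mm(\{u\le\tau<b-a-\kappa\eps\})\ge\mathcal V(0)-\kappa\eps M\qquad\forall\tau\ge0 .
\]
It remains to integrate over $\tau\in[s-a,t-a-\eps]$.
\end{proof}

We always lift $G$ by choosing a 1-Lipschitz lift of $b-\eps G$. Thus $\eps\,\d G=\ell-p$ with $\|p\|\le1$, and in particular $\d G(v)\ge0$. To estimate $\mathcal E$ we use Lemma \ref{le:calc}, which gives
\begin{equation}\label{eq:slack}
\mathcal E(f)\le\int^*\mathsf S(\ell-\d f),\qquad\text{where }\mathsf S(p):=\|p\|-p(v).
\end{equation}
From now on $g_0:=(1-\sfd(\cdot,o))_+$. Together with $\vartheta=(3-\sfd(\cdot,o))_+$, it satisfies the hypotheses of Proposition \ref{prop:ext} other than the bound on $\mathcal E$, with constants $M_0,R_0$ depending only on $N$. We also fix a smooth $\chi:\R\to[0,1]$, supported in $[1,3]$ and equal to 1 on $[\frac32,\frac52]$.

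\begin{proposition}\label{prop:one}
If $n=1$, then \eqref{eq:goal} holds.
\end{proposition}
\begin{proof}
By \eqref{eq:slack}, $\mathcal E(g_0/4)=0$. Apply Proposition \ref{prop:ext} with $\Lambda=1/T$ and put $h:=\chi(b/T)(G-\kappa)_+$. Then $\mm(\{h>0\})\le CT$, $\int h\ge cT$ and $\int|\D h|\le\int^*|\d h(v)|\le C$.
\end{proof}

\subsection{Planes with orthogonal extreme points}\label{se:orth}
In this section $n=2$ and we assume that
\begin{equation}\label{eq:orth}
\text{some extreme point of the dual unit ball vanishes at some extreme point of the unit ball.}
\end{equation}
This is the case, for instance, if the norm is strictly convex or differentiable. We choose coordinates in which the vector $e_1$ and the covector $(0,1)$ are such extreme points, and the covector $(1,0)$ has norm 1. If the unit covectors equal to 1 at $e_1$ form a non-trivial segment, we take $(1,0)$ in its interior.

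We first describe the dual pairs. Let $k(y):=\|(1,y)\|$, and let $k'$ be its right derivative. For $|y|\le1$ put
\[
\ell:=\frac{(1,y)}{k(y)},\quad v:=\big(k(y)-yk'(y),\,k'(y)\big),\quad w:=(-y,1),\quad\beta(t):=k(y+t)-k(y)-k'(y)t .
\]
Then $\mathsf S((1,y+t))=\beta(t)\ge0$. So the convex function $\mathsf S$ has a minimum equal to 0 at $\ell$, and $(\ell,v)$ is a dual pair. Every covector can be written as $p=p_1(1,y)+(0,p(w))$. Since $\mathsf S$ is sublinear and $\mathsf S(\ell)=0$, adding a positive multiple of $\ell$ to $p$ does not increase $\mathsf S(p)$. Therefore
\begin{equation}\label{eq:cell}
\mathsf S(p)\le\beta(Cp(w))\ \text{ if }\|p-\ell\|\le c,\qquad\beta(p(w)/C)\le1-p(v)\ \text{ if }\|p\|\le1 .
\end{equation}
We also have $\ell(w)=0$ and $\|p\|\le C(|p(v)|+|p(w)|)$. All this holds equally with the two coordinates exchanged.

\begin{lemma}\label{le:needle}
For $T\ge C$ there are non-negative $g,\vartheta\in\Lip_c(B_{CT}(o))$, with $g\le1$, and a lift of $g$, such that $|\phi_2|\le C$ and $\vartheta\ge2$ on $\supp g$, and
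\[
\int g\ge cT,\qquad\int|\D\vartheta|\le CT,\qquad\int^*|\d g(e_1)|^2\le\frac CT .
\]
\end{lemma}
\begin{proof}
Let $\Omega:=\{R_0+2\le\phi_1\le4T\}\cap\bar B_{6T}(o)$. We apply Proposition \ref{prop:ext} to $g_0$, with $\Lambda\le1/T$ and with dual pairs corresponding to $|y|\le T^{-2}$. For these pairs $|b-\phi_1|\le1$ on $\bar B_{6T}(o)$. We claim that some convex combination $\bar g$ of the resulting functions $G$ satisfies on $\Omega$
\begin{equation}\label{eq:claim}
\|\d\bar g\|\le C(1+\Gamma),\qquad|\d\bar g(e_1)|\le CT^{-2}(1+\Gamma),\qquad\text{where }\int^*_\Omega\Gamma^2\le CT .
\end{equation}
Here $\Gamma$ stands for a sequence of non-negative functions on the $X_j$.

If $k$ is constant near 0, take $y=0$ and $\eps=c$, so that $v=e_1$ and $\mathcal E(\eps g_0)=0$. Then $\|\d G\|\le C$ and $\int_\Omega^*|\d G(e_1)|\le C\Lambda T$. So $\bar g:=G$ works for $\Lambda$ small. In Steps 1 to 3 we treat the other case, in which 0 is the only minimum point of $k$.

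\textbf{Step 1: averaging over directions.} For $\iota>0$, let $J_\iota$ be the set of points at which $k$ has a subgradient in $[-\iota,\iota]$. For small $\iota$ these sets are compact intervals, and they decrease to $\{0\}$. The vectors $(1,\sigma)$ of norm 1 correspond to the subgradients $\sigma$ of $k$ at 0. As $e_1$ is extreme, a one-sided derivative of $k$ vanishes at 0, so $J_\iota$ has positive length. Fix $\iota\le T^{-2}$ with $J:=J_\iota\subset[-T^{-2},T^{-2}]$, and then $\iota'>0$ with $|J_{\iota+\iota'}|\le2|J|$. Constants $C'$ may depend on $T,\iota,\iota'$.

For small $\lambda>0$, consider those intervals $I_i:=\{y\in J:\ i\lambda\le k'(y)<(i+1)\lambda\}$ which have positive length. There are at most $C/\lambda$ of them. Let $y_i$ be the midpoint of $I_i$, let $\ell_i,v_i,w_i,\beta_i$ be the associated objects, and put $\eps_i:=c|I_i|$. Then $\|v_i-e_1\|\le C\iota$, and $\beta_i(t)\le\lambda|t|$ for $|t|\le|I_i|/2$.

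If $c$ is small, \eqref{eq:slack} and \eqref{eq:cell} give $\mathcal E(\eps_ig_0)\le C\lambda\eps_i$. We can thus take $\Lambda=C\lambda$, and we obtain functions $G_i$ with $\eps_i\,\d G_i=\ell_i-p_i$ and $\|p_i\|\le1$. Put
\[
g_\lambda:=\frac{\sum_i\eps_iG_i}{\sum_i\eps_i},\qquad\Sigma_\lambda:=\frac1{\lambda|J|}\sum_i\big(1-p_i(v_i)\big).
\]
Then $\sum_i\eps_i=c|J|$, and
\begin{equation}\label{eq:sigma}
\int^*_\Omega\Sigma_\lambda\le CT,\qquad0\le\Sigma_\lambda\le C'/\lambda^2 .
\end{equation}

\textbf{Step 2: a pointwise quadratic estimate.} Fix a point, put $\tau_i:=p_i(w_i)/C$ as in \eqref{eq:cell}, and let $m:=1+\sqrt{\Sigma_\lambda}$. Let $K_i$ be the set of $y$ between $y_i$ and $y_i+\tau_i$ such that $|k'(y)-k'(y_i)|<m\lambda$. Then
\[
1-p_i(v_i)\ge\beta_i(\tau_i)\ge m\lambda\big(|\tau_i|-|K_i|\big).
\]
The sets $K_i$ lie in $J_{\iota+m\lambda}\cap[-C,C]$, and each $y$ belongs to at most $2m+2$ of them. Summing over $i$, we get
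\[
\frac1{|J|}\sum_i|\tau_i|\le\frac{\Sigma_\lambda}m+4m\,\frac{\min\{|J_{\iota+m\lambda}|,C\}}{|J|}.
\]
If $m\lambda\le\iota'$, the right-hand side is at most $9m$. If $m\lambda>\iota'$ and $\lambda<\iota'/2$, then $m\le4\lambda\Sigma_\lambda/\iota'$, so it is at most $C'\lambda\Sigma_\lambda$. Recall that $\|\ell_i-p_i\|\le C(1-p_i(v_i)+|\tau_i|)$ and $\|v_i-e_1\|\le C\iota$. We conclude that
\[
\|\d g_\lambda\|\le C\big(1+\sqrt{\Sigma_\lambda}\big)+C'\lambda\Sigma_\lambda,\qquad|\d g_\lambda(e_1)|\le C\iota\big(1+\sqrt{\Sigma_\lambda}\big)+C'\lambda\Sigma_\lambda .
\]

\textbf{Step 3: averaging over $\lambda$.} By \eqref{eq:sigma} we have $\int_\Omega^*(\lambda\Sigma_\lambda)(\lambda'\Sigma_{\lambda'})\le C'\lambda/\lambda'$ for $\lambda\le\lambda'$. Hence the average of $\lambda\Sigma_\lambda$ over $\lambda=2^{-l}$, $l_0<l\le2l_0$, has squared $L^2$-norm on $\Omega$ at most $C'/l_0$. For large $l_0$, the corresponding average $\bar g$ of the functions $g_\lambda$ satisfies \eqref{eq:claim}. Indeed, one can take for $\Gamma$ the average of $\sqrt{\Sigma_\lambda}+C'T^2\lambda\Sigma_\lambda$.

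\textbf{Step 4: truncation.} By Proposition \ref{prop:ext}, on $\Omega$ we have $0\le\bar g\le1$, with $\bar g=0$ outside $B_{5T}(o)$. Also $\int_\Omega\bar g\le CT$ and $\int_{\Omega\cap B_C(o)}\bar g\ge c$. So there is $c_0>0$, depending only on $N$, such that $\int_{\Omega\cap B_C(o)}(\bar g-3c_0)_+\ge c_0$. The set $\Omega\cap\{\bar g\ge c_0\}$ has measure at most $CT$.

Let $q:=\chi_0(\phi_2)(\bar g-3c_0)_+$ on $\Omega$, where $\chi_0$ is a cut-off function equal to 1 on $\phi_2(B_C(o))$. By \eqref{eq:claim}, $\int_\Omega^*|\d q(e_1)|\le C/T$. Integrating by parts as in \eqref{eq:slab}, we see that the density of $(\phi_1)_\sharp(q\mm|_\Omega)$ has total variation at most $C/T$ on $(R_0+2,4T)$. For large $T$ it is therefore at least $c$ on this interval. Put
\[
g:=\chi(\phi_1/T)\,q,\qquad\vartheta:=\chi_1(\phi_1/T)\,(\bar g-c_0)_+/c_0,
\]
both extended by zero outside $\Omega$. Here $\chi_1$ is a cut-off function equal to 1 on $[1,3]$ and supported in $[\frac12,\frac72]$. The required bounds follow from \eqref{eq:claim} and Lemma \ref{le:calc} b).
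\end{proof}

\begin{proposition}\label{prop:orth}
If $n=2$ and \eqref{eq:orth} holds, then \eqref{eq:goal} holds.
\end{proposition}
\begin{proof}
Take $g,\vartheta$ from Lemma \ref{le:needle}. We now use the dual pairs built from $k(y):=\|(y,1)\|$, for which $\ell=(y,1)/k(y)$ and $w=(1,-y)$. Choose $\delta\le1/T$ such that the measure $k''$ has no atoms at $\pm\delta$, and so small that
\[
\Gamma:=|\d g(e_1)|+\delta|\d g(e_2)|\qquad\text{satisfies}\qquad\int^*\Gamma^2\le C/T .
\]
Since $(0,1)$ is extreme, $\mu:=k''((-\delta,\delta))>0$. For $t\ge0$ put
\[
\omega_y(t):=k(y+t)+k(y-t)-2k(y)=\int(t-|y-y'|)_+\,k''(\d y').
\]
Then $t^{-2}\int_{-\delta}^\delta\omega_y(t)\,\d y\to\mu$ as $t\downarrow0$. Let $C_1$ be the constant in \eqref{eq:cell}. For small $\eps$ we get
\[
\int_{-\delta}^\delta\int^*\omega_y(C_1\eps\Gamma)\,\d y\le C\mu\frac{\eps^2}T<2CT\int_{-\delta}^\delta\omega_y(\eps/T)\,\d y .
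\]
The limit in $j$ commutes with the integral in $y$ by equicontinuity. So there is $|y|\le\delta$ such that $\omega:=\omega_y(\eps/T)$ satisfies $\int^*\omega_y(C_1\eps\Gamma)<2CT\omega$. In particular $0<\omega\le2\eps/T$.

Since $|\d g(w)|\le\Gamma$, inequalities \eqref{eq:slack} and \eqref{eq:cell} give $\mathcal E(\eps g)\le CT\omega$. Also $|b|\le C$ on $\supp g$. For $\eps$ small we can therefore apply Proposition \ref{prop:ext}, with $M=CT$, $R=C$ and $\Lambda=C\omega/\eps\le C/T$. Put $h:=\chi(b/T)(G-\kappa)_+$. This function is supported in $B_{CT}(o)$, and with $S:=\{T\le b\le3T,\ G\ge\kappa\}$ we have
\[
\mm(S)\le CT^2,\qquad\int h\ge cT^2,\qquad\int_S^*\d G(v)\le CT^2\frac\omega\eps\le CT .
\]
Hence $\int^*|\d h(v)|\le CT$.

Choose the sign for which $\beta(\pm\eps/T)\ge\omega/2$. By convexity, $\pm t\le\frac\eps T+\frac{2\eps}{T\omega}\beta(t)$ for all $t\in\R$. So \eqref{eq:cell}, applied to $p=\ell-\eps\,\d G$, gives
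\[
\mp\d G(w)\le\frac CT+\frac{C\eps}{T\omega}\,\d G(v).
\]
Since $\d b(w)=0$, we deduce that $\int^*(\mp\d h(w))_+\le CT$. But $\int^*\d h(w)=0$, so $\int^*|\d h(w)|\le CT$. By Lemma \ref{le:calc} b) we conclude that $\int|\D h|\le CT$.
\end{proof}

\subsection{The remaining planes}
In this section $n=2$ and \eqref{eq:orth} fails, as it does for most polygonal norms. For a unit vector $v$ put
\[
v^\perp:=\det(v,\cdot),\qquad C_v:=\{p:\ \|p\|=p(v)\},\qquad F_v:=C_v\cap\{\|p\|=1\}.
\]
We call $v$ a \emph{vertex} if $F_v$ is a non-trivial segment. Vertices are extreme points.

For every extreme point $v$, the covector $v^\perp$ lies in the interior of $C_{v'}$ for a unique vertex $v'$, which is not parallel to $v$. The extreme points of a planar convex body form a compact set, and these interiors are disjoint. So the vertices of the form $v'$ make up a finite symmetric set $\mathcal F$.

We first show that the analytic dimension does not increase in the limit.

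\begin{proposition}\label{prop:stable}
For every Lipschitz $f$ on $Y$ and a.e.\ $y$ we have $\lip(f-\partial f(y)\circ\phi)(y)=0$.
\end{proposition}
\begin{proof}
\textbf{Step 1: a second blow-up.} Suppose not. Pick a Lebesgue point $y$ of $\partial f$ at which the claim fails, at which $f$ and $\phi$ are differentiable in a chart of $Y$, and at which Theorem \ref{thm:known} a) holds for that chart. Blow up $Y$, $\phi$ and $f-\partial f(y)\circ\phi$ at $y$. A diagonal argument gives a new $V$-limit and a function $z$ on it with $\partial z=0$. Each function $\ell\circ\phi+\zeta z$, with $\zeta\in\R$, has local Lipschitz constant everywhere equal to its global one, which we call $\mathsf N(\ell,\zeta)$. Moreover $\mathsf N(0,1)>0$.

Call \emph{field} the differential $\xi=\d z$ of any lift of $z$, and write $\E:=\int^*_{B_1(o)}$. In this proof, a relation between fields is said to hold if it holds on $B_1(o_j)$ up to an error which vanishes in measure. Fields are bounded, form a convex set and satisfy $\E\xi=0$. Let $\zeta\ne0$. Lemma \ref{le:calc} b) and the existence of lifts with the same Lipschitz constant give
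\begin{equation}\label{eq:static}
\mathsf N(\ell,\zeta)\le\E\|\ell+\zeta\xi\|\ \text{ for every field }\xi,\qquad\|\ell+\zeta\xi'\|\le\mathsf N(\ell,\zeta)\ \text{ for some field }\xi'.
\end{equation}
Since $\E(\ell+\zeta\xi)(v)=\ell(v)$ for every field, we deduce the following:
\begin{equation}\label{eq:improve}
\text{if }\ell+\zeta\xi\in C_v,\text{ then some field }\xi'\text{ satisfies }\ell+\zeta\xi'\in\ell(v)F_v,\text{ and hence }\xi'(v)=0 .
\end{equation}

\textbf{Step 2: a contraction.} Let $A_0$ be the infimum of the numbers $A$ for which there are $v\in\mathcal F$ and a field of the form $\xi=a\,v^\perp$ with $a\le A$. Such fields exist by \eqref{eq:improve}, with $\ell$ in the interior of $C_v$ and $\zeta$ small. Since $\E a=0$, we have $\mathsf N(0,1)\le\E\|\xi\|\le2A\|v^\perp\|$. Thus $A_0>0$.

Take such $A,v,\xi$. Then $Av^\perp-\xi=(A-a)v^\perp\in C_{v'}$. So \eqref{eq:improve} gives a field $\xi'=a'v'^\perp$ with $Av^\perp-\xi'\in A\|v^\perp\|F_{v'}$. We evaluate at $v$ and use $-v'^\perp(v)=v^\perp(v')=\|v^\perp\|$, obtaining
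\begin{equation}\label{eq:contr}
a'\in A\,\{p(v):\ p\in F_{v'}\}\subset[-A,A].
\end{equation}
Suppose that the last inclusion is strict for every $v\in\mathcal F$. Then there is $\theta<1$, depending only on $V$, such that $a'\le\theta A$ or $-a'\le\theta A$. As $\mathcal F$ is symmetric, this gives $A_0\le\theta A_0$, a contradiction.

\textbf{Step 3: the square.} Otherwise, for some $v$, the dual unit ball contains the corners of the parallelogram $\{|p(v)|\le1,\ |p(v')|\le1\}$, and so coincides with it. Choose coordinates in which $\|p\|=\max\{|p_1|,|p_2|\}$ and $\det(e_1,e_2)=1$. Then $\mathcal F=\{\pm e_1,\pm e_2\}$.

Let $A>A_0$. Using \eqref{eq:contr} twice, we find fields $(a_1,0)$ and $(0,a_2)$ with $|a_1|,|a_2|\le A$. Then $|a_1+a_2|+|a_1-a_2|\le2A$. Up to reflecting a coordinate, we may thus assume that $\E|a_1-a_2|\le A$. For the field $\xi:=\frac12(a_1,a_2)$ and small $\zeta>0$ we get
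\[
\E\|(1,1)+\zeta\xi\|=1+\tfrac\zeta4\,\E|a_1-a_2|\le1+\zeta A/4 .
\]
By \eqref{eq:static}, some field $\xi'$ satisfies $\xi'_1,\xi'_2\le A/4$. Hence, for small $\zeta'>0$,
\[
(-1,\,1-\zeta'A/2)+\zeta'\xi'\in C_{-e_1}.
\]
By \eqref{eq:improve} there is then a field $(0,a)$ with $a\le A/2$. So $A_0\le A_0/2$, which is again a contradiction.
\end{proof}

\begin{lemma}\label{le:flow}
For every vertex $v$ there are $C$-Lipschitz, measure preserving maps $\Phi_t:Y\to Y$, $t\ge0$, such that $\phi\circ\Phi_t=\phi-tv$ and $\sfd(\Phi_sz,\Phi_tz)\le|t-s|$.
\end{lemma}
\begin{proof}
Take $\ell$ in the interior of the segment $F_v$, so that $(\ell,v)$ is exposed. Fix $c_0\in(0,\frac12)$ such that $\bar B_{2c_0}(\ell)\subset C_v$. Let $0\le f\in\Lip_c(Y)$ be $c_0$-Lipschitz.

By Lemma \ref{le:calc} we have $|\D(b-f)|=\partial(b-f)(v)$, so $\mathcal E(f)=0$. By \eqref{eq:coarea}, the set $E_a:=\{b-f\le a\}$ is 0-minimal for a.e.\ $a$. From every point one can decrease $b-f$ at rate at least $\frac12$, by following a geodesic on which $b$ decreases at unit rate. Hence $E_a=\supp(\mm|_{E_a})$, and Proposition \ref{prop:hk} applies with $s=0$ and $\tilde u:=\min\{b-a,\,2(b-f-a)\}$. Together with \eqref{eq:vol}, it shows that $\mathcal V$ is constant. Integrating in $a$, we see that the 3-Lipschitz function
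\[
f_t(z):=b(z)-t-\min_{\bar B_t(z)}(b-f)\qquad\text{satisfies}\qquad\int f_t=\int f .
\]

Let $\mathcal R_t(z):=\bar B_t(z)\cap\phi^{-1}(\phi(z)-tv)$, which is non-empty and compact, and put $f^*(z):=\max_{\mathcal R_t(z)}f$. We have $f^*\le f_t$, while $\int f^*\ge\int f$ by \eqref{eq:transl}. So $f^*=f_t$ a.e.\ and $\int f^*=\int f$. By homogeneity, the last identity holds for all $0\le f\in\Lip_c(Y)$.

The map $f\mapsto f^*$ is subadditive and preserves integrals, so it is additive a.e. Testing with countably many pairs of functions with disjoint supports, we find that $\mathcal R_t(z)$ is a single point $\Phi_t(z)$ for a.e.\ $z$. The identity $f\circ\Phi_t=f_t$ shows that $\Phi_t$ preserves $\mm$ and has a $3/c_0$-Lipschitz representative. Finally, for $s<t$ and $y\in\mathcal R_s(z)$ we have $\mathcal R_{t-s}(y)\subset\mathcal R_t(z)$, which gives the last claim.
\end{proof}

\begin{proposition}\label{prop:rest}
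If $n=2$ and \eqref{eq:orth} fails, then \eqref{eq:goal} holds.
\end{proposition}
\begin{proof}
Let $\Phi,\Phi'$ be the maps associated with two independent vertices $v,v'$. By Proposition \ref{prop:stable} and Lemma \ref{le:flow}, every Lipschitz $f$ satisfies, almost everywhere,
\[
|\D f|=\|\partial f\|,\qquad\partial(f\circ\Phi_t)=(\partial f)\circ\Phi_t,\qquad\frac{\d}{\d t}f\circ\Phi_t=-\partial f(v)\circ\Phi_t .
\]
The same holds for $\Phi'$ and $v'$. Hence the function
\[
\bar h:=\int_0^T\!\!\int_0^Tg_0\circ\Phi_s\circ\Phi'_t\,\d s\,\d t
\]
satisfies $\int\bar h\le T^2$ and $\int(|\partial\bar h(v)|+|\partial\bar h(v')|)\le4T$. It is supported in $B_{CT}(o)$.

The integrand is $C$-Lipschitz in $(s,t)$. So $\bar h\ge c$ on each of the sets $(\Phi_s\circ\Phi'_t)^{-1}(B_{1/2}(o))$, $s,t\in[0,T]$. Each of these has measure at least $2^{-N}$ and projects into $B_{1/2}(sv+tv')$, so one can find $T^2/C$ of them which are disjoint. Therefore $h:=(\bar h-c/2)_+$ satisfies \eqref{eq:goal}.
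\end{proof}

\subsection{Rectifiability}\label{se:rect}
We can now collect the previous results.

\begin{theorem}\label{thm:main}
Let $(X,\sfd,\mm)$ be a $\CD(K,N)$ space, with $K\in\R$ and $N\in(1,\infty)$, and let $(U,\phi)$ be a chart of dimension $n\in\{1,2\}$. Then:
\begin{itemize}
\item[a)] for a.e.\ $x\in U$, the only tangent of $X$ at $x$ is $V_x$ with a multiple of $\mathcal L^n$, and
\[
\sup_{y,z\in B_r(x)}\big|\sfd(y,z)-\|\phi(y)-\phi(z)\|_x\big|=o(r)\qquad\text{as }r\downarrow0;
\]
\item[b)] for every $\eps>0$, almost all of $U$ is covered by countably many Borel sets, on each of which $\phi$ is a $(1+\eps)$-biLipschitz map into an $n$-dimensional normed space;
\item[c)] $\mm|_U\ll\mathcal H^n$.
\end{itemize}
Moreover, if $\mm$ is concentrated on an $\mathcal H^3$-negligible set, then these conclusions hold for every chart. In particular, every $\CD(K,N)$ space of Hausdorff dimension less than $3$ is rectifiable.
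\end{theorem}
\begin{proof}
By Propositions \ref{prop:one}, \ref{prop:orth} and \ref{prop:rest}, every $V$-limit with $\dim V\le2$ satisfies \eqref{eq:growth}. By Proposition \ref{prop:blow} and Theorem \ref{thm:flat}, for a.e.\ $x\in U$ every blow-up of $\phi$ at $x$ is an isometry onto $V_x$ which sends the measure to a multiple of $\mathcal L^n$. This gives a), by compactness.

For b), partition $U$ into sets of small diameter on which $\|\cdot\|_x$ is almost constant and the estimate in a) is uniform. Then c) follows from b) and Theorem \ref{thm:known} c).

Finally, by Theorem \ref{thm:known} c) again, a subset of positive measure of an $n$-dimensional chart has positive $\mathcal H^n$-measure. So if $\mm$ is concentrated on an $\mathcal H^3$-negligible set, all charts have dimension at most 2.
\end{proof}

\end{document}
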